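\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\PPP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\Eh}{\hat E}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\title{Bundles on abelian varieties:\\ Nahm transform and moduli in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For bundles of index zero on an abelian variety of any dimension, we show that exactly one Kobayashi--Hitchin correspondence commutes with the Nahm transform. Its metrics have constant Bergman density, and they exist precisely on polystable bundles. On them the Nahm transform is an involution and a K\"ahler isometry of moduli spaces. Under large ample twists they converge to Hermitian--Yang--Mills metrics, and the metric on moduli converges to the $L^2$ metric. We also prove a sharp bound on the charge.
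\end{abstract}

\section{Introduction}

On a flat four-torus, and on the cylinder $\R\times T^3$, the Nahm transform, the Kobayashi--Hitchin correspondence and the Fourier--Mukai transform fit into a commuting square. We construct such a square on abelian varieties of arbitrary dimension.

\textbf{The Nahm transform.} Twist a unitary connection on a flat torus by all flat line bundles. In good cases the kernels of the twisted Dirac operators form a bundle on the dual torus, and $L^2$ projection gives that bundle a connection. The construction is due to Nahm \cite{Nahm}. On the four-torus it is an involution on instantons without flat factors, and an isometry of their moduli spaces \cite{Schenk,BvB}. Charbonneau and Hurtubise \cite{CH} proved bijectivity for $\R\times T^3$ with generic limits. They also recorded that a transform in higher dimension was wanted and largely missing.

Outside dimension four, the known positive results concern special connections: those of constant central curvature \cite{GHPT}, and hyperholomorphic ones \cite{BJ,BBH}. Whitehead \cite{Wh} has recently shown that the transform fails for $\mathrm{Spin}(7)$ instantons, even after twisting by a high power of a positive line bundle. It also fails for Hermitian--Yang--Mills (HYM) connections, for an elementary reason given in Section \ref{sec:fail}. We therefore ask which equation the transform does preserve, and when that equation can be solved.

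\textbf{The Kobayashi--Hitchin correspondence.} A holomorphic bundle on a compact K\"ahler manifold has an HYM metric exactly when it is slope polystable \cite{NS,D85,UY}. Wang \cite{W02,W05}, following Donaldson \cite{D01}, proved a finite-dimensional counterpart: Gieseker polystability is detected by balanced metrics, and these approximate HYM metrics. Balanced metrics can be found by iteration \cite{D09,Sey}, and the linearised iteration is a Berezin transform \cite{IP}.

This is the work closest to ours. Our equation is Wang's, averaged over the dual torus. The averaging makes the problem infinite-dimensional, so geometric invariant theory no longer applies. In return the equation becomes symmetric in the two tori. Our existence proof is modelled on matrix and operator scaling \cite{Sink,Gur}, and uses decreasing rearrangements in place of finitely many singular values.

\textbf{The Fourier--Mukai transform.} Mukai \cite{Mukai} showed that the Poincar\'e bundle identifies the derived categories of dual abelian varieties. A bundle has \emph{index zero} if none of its flat twists has higher cohomology; every bundle does after a sufficiently ample twist. The transform of such a bundle is again a bundle, and its dual again has index zero. Slope stability is not preserved. The appropriate slope is the ratio of Euler characteristic to rank, two numbers which the transform exchanges.

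\textbf{The case at hand.} Let $T$ be an abelian variety of dimension $g$, with dual $T^*$. The square is
\begin{equation}\label{square}
\begin{array}{ccc}
(E,h)\text{ on }T&\overset{\text{Nahm}}{\longleftrightarrow}&(E^\dagger,h^\dagger)\text{ on }T^*\\[4pt]
\Big\updownarrow{\scriptstyle\text{Kob.--Hit.}}&&\Big\updownarrow{\scriptstyle\text{Kob.--Hit.}}\\[4pt]
E\text{ on }T&\overset{\text{Fourier--Mukai}}{\longleftrightarrow}&E^\dagger\text{ on }T^*.
\end{array}
\end{equation}
Its entries, defined fully below, are as follows.
\begin{itemize}
\item $E$ is a holomorphic bundle of index zero, of rank $n$ and \emph{charge} $k=\chi(E)$. It is $\chi$-polystable, a condition that compares sections per unit rank of subsheaves with $k/n$.
\item $E^\dagger$ is the dual of its Fourier--Mukai transform. It has rank $k$ and charge $n$.
\item $h$ is a \emph{reciprocal} metric: the Bergman function of $(E,h)$, averaged over all flat twists, is the constant $k/n$.
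\item $h^\dagger$ is dual to the $L^2$ metric on the kernels of the Dirac operators. It is also reciprocal.
\end{itemize}
We prove four things.
\begin{itemize}
\item All the arrows are bijections, and no other choice of metrics makes the square commute (Theorem \ref{thm:square}).
\item Every irreducible HYM connection for a polarisation $L$ is the smooth limit of reciprocal connections on the twists $E\otimes L^m$ (Theorem \ref{thm:limit}).
\item The Nahm transform is an isometry for a natural K\"ahler metric on moduli, whose limit under twisting is the $L^2$ metric (Theorems \ref{thm:isometry} and \ref{thm:WP}).
\item The charge satisfies $k/n\le (c_1/n)^g/g!$, with equality only for constant central curvature (Theorem \ref{thm:bound}).
\end{itemize}

There are two limitations. Reciprocity is a nonlocal equation, of which HYM is only the limit. We also do not treat intermediate index, where the classical four-torus transform lives, nor $G_2$ and $\mathrm{Spin}(7)$ instantons that are not holomorphic.

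Sections \ref{sec:FM} and \ref{sec:Nahm} describe the bottom and top rows of \eqref{square}, and Section \ref{sec:KH} constructs the vertical arrows. Section \ref{sec:HYM} recovers HYM connections. Section \ref{sec:moduli} concerns moduli.

\section{The bottom horizontal arrow: the Fourier--Mukai transform}\label{sec:FM}

\subsection{Bundles of index zero}

Write $T=V/\Gamma$. Let $\PPP$ be the normalised Poincar\'e bundle on $T\times T^*$, with restrictions $L_\xi$ to $T\times\{\xi\}$ and $L_x$ to $\{x\}\times T^*$. Give $\PPP$ a metric with translation-invariant curvature; it is flat on each $L_\xi$ and each $L_x$. The Haar measures $dx$ and $d\xi$ have total mass one.

By \cite[Theorem 2.2]{Mukai}, the integral functor with kernel $\PPP$ is an equivalence of derived categories. It sends the skyscraper sheaf $\OO_x$ to $L_x$. A nonzero holomorphic bundle $E$ has \emph{index zero} if
\[H^i(T,E\otimes L_\xi)=0\qquad\text{for all }i>0\text{ and }\xi\in T^*.\]
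Its transform is then a bundle $\Eh$ of rank $k=\chi(E)>0$, with fibres $H^0(T,E\otimes L_\xi)$. Put $E^\dagger=\Eh^*$. Evaluation of sections,
\[s(x,\xi)\colon \Eh_\xi\longrightarrow E_x\otimes\PPP_{x,\xi},\qquad \sigma\mapsto\sigma(x),\]
is a holomorphic section of $(E\boxtimes E^\dagger)\otimes\PPP$.

\begin{proposition}\label{prop:FM}
The bundle $E^\dagger$ has index zero, and $a\mapsto a\circ s(x,\cdot)$ is an isomorphism $E_x^*\to H^0(T^*,E^\dagger\otimes L_x)$. Thus $E^{\dagger\dagger}=E$, and $s$ is also the evaluation section of $E^\dagger$.
\end{proposition}
\begin{proof}
The equivalence gives $H^i(T^*,E^\dagger\otimes L_x)=\Ext^i(\Eh,L_x)=\Ext^i(E,\OO_x)$. This is $E_x^*$ for $i=0$ and vanishes otherwise. The functor sends $a\colon E\to\OO_x$ to the map $\sigma\mapsto a(\sigma(x))$.
\end{proof}

The roles of $T$ and $T^*$ are therefore symmetric. Fix smooth reference metrics on $E$ and $\Eh$, with respect to which adjoints are taken.

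\begin{lemma}\label{lem:thick}
There is $c>0$ such that, for all measurable $G\subset T$ and $G'\subset T^*$ of measure at least $\frac12$,
\[\int_G s^*s\,dx\ge c\ \text{ at every }\xi,\qquad \int_{G'}ss^*\,d\xi\ge c\ \text{ at every }x.\]
\end{lemma}
\begin{proof}
By symmetry it is enough to prove the first inequality. If it fails, there are unit vectors $\sigma_j\in\Eh$ converging to some $\sigma$, and sets $G_j$ of measure at least $\frac12$, with $\int_{G_j}|\sigma_j(x)|^2dx\to0$. The functions $|\sigma_j|$ converge uniformly to $|\sigma|$. Since $\sigma$ is a nonzero holomorphic section, $|\sigma|$ is bounded below on a set of measure $\frac34$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:hol}
Let $u$ and $v$ be measurable endomorphisms of $E$ and $\Eh$ with $us=sv$ almost everywhere. Then $u$ agrees almost everywhere with a holomorphic endomorphism.
\end{lemma}
\begin{proof}
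For $\xi$ in a set $\Xi$ of full measure and $\sigma\in\Eh_\xi$, the section $u\sigma$ agrees almost everywhere with the holomorphic section $v\sigma$. If a covector $a\in E_x^*$ kills all these $\sigma$, then $a\circ s(x,\cdot)$ vanishes on $\Xi$, so $a=0$ by Proposition \ref{prop:FM}. After local trivialisation of the $L_\xi$, such sections therefore supply a holomorphic frame of $E$ near any point. The endomorphism $u$ sends this frame to holomorphic sections.
\end{proof}

\subsection{Stability}\label{sec:fail}

The transform does not respect slope stability. Suppose that $T$ has Picard number at least two. Choose a rational ample class $\omega$ and a rational divisor class $\eta\ne0$ with $\eta\cdot\omega^{g-1}=0$, and view both as Hermitian forms. If a line bundle $M$ has positive class $\alpha$, then $c_1(M^\dagger)/\rk M^\dagger=\alpha^{-1}$, by \cite[Proposition 3.11]{Mukai}. Take three line bundles with classes $\ell(\omega+t\eta)$, where $t=-t_0,0,t_0$, with $t_0$ small and rational and $\ell$ sufficiently divisible. Their sum is HYM for $\omega$. But the trace of $(\omega+t\eta)^{-1}$ against any K\"ahler form on $T^*$ is strictly convex in $t$. So the transform of the sum is not semistable for any K\"ahler class.

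For a coherent subsheaf $F\subset E$, let $k(F)$ be the generic value of $\dim H^0(T,F\otimes L_\xi)$. This is the continuous rank of \cite{Barja}, and it is attained outside a proper analytic subset of $T^*$. We call a bundle $E$ of index zero \emph{$\chi$-stable} if
\[\frac{k(F)}{\rk F}<\frac kn\qquad\text{whenever }0<\rk F<n.\]
It is \emph{$\chi$-polystable} if it is a direct sum of $\chi$-stable bundles with a common ratio of charge to rank. A $\chi$-stable bundle is indecomposable, since rank and charge are both additive.

\section{The top horizontal arrow: the Nahm transform}\label{sec:Nahm}

Let $h$ be a Hermitian metric on a bundle $E$ of index zero. For any flat K\"ahler metric on $T$, the kernel of the Dirac operator $\db+\db^*$ twisted by $E\otimes L_\xi$ is $\Eh_\xi$. Give it the norm
\[\|\sigma\|^2=k\int_T|\sigma|_h^2\,dx.\]
The bundle $\Eh$ is a holomorphic subbundle of the flat Hilbert bundle with fibres $L^2(T,E\otimes L_\xi)$. Its Chern connection is therefore the projected connection, which is the usual Nahm transform. We write $h^\dagger=N(h)$ for the dual metric on $E^\dagger$. The same recipe, with $n$ in place of $k$, takes metrics on $E^\dagger$ to metrics on $E$.

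Represent $h$ by a positive endomorphism $A$ of $E$, relative to the reference metric. Represent a metric on $E^\dagger$ by the positive endomorphism $K$ of $\Eh$ for which $K^{-1}$ represents the dual metric. Then
\begin{equation}\label{N}
N(A)=\Bigl(k\int_Ts^*As\,dx\Bigr)^{-1},\qquad N(K)=\Bigl(n\int_{T^*}sKs^*\,d\xi\Bigr)^{-1}.
\end{equation}
So $N$ reverses the order on metrics, satisfies $N(cA)=c^{-1}N(A)$, and is continuous from $C^0$ to $C^\infty$.

We call $h$ \emph{reciprocal} if $N(N(h))=h$. If $h$ and $h^\dagger$ are used as the reference metrics, reciprocity reads
\begin{equation}\label{rec}
\int_{T^*}ss^*\,d\xi=\frac1n\ \text{ on }E,\qquad \int_Ts^*s\,dx=\frac1k\ \text{ on }\Eh.
\end{equation}
The second equation is just the definition of $h^\dagger$. To interpret the first, choose a basis $\sigma_{\xi,1},\dots,\sigma_{\xi,k}$ of $\Eh_\xi$ that is orthonormal for $\int|\sigma|_h^2dx$, and define the \emph{Bergman density}
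\[B_h(x)=\int_{T^*}\sum_j\sigma_{\xi,j}(x)\,\sigma_{\xi,j}(x)^*\,d\xi=k\int_{T^*}ss^*\,d\xi\ \in\End E_x.\]
Always $\int\tr B_h\,dx=k$, and $h$ is reciprocal exactly when $B_h=k/n$.

\begin{proposition}\label{prop:forced}
If $h$ is reciprocal, so is $h^\dagger$. If $N(N(h))$ is a constant multiple of $h$, then $h$ is reciprocal.
\end{proposition}
\begin{proof}
For the first statement, apply $N$ to the equation $N(N(h))=h$. In the second case $B_h$ is a constant scalar, and $\int\tr B_h\,dx=k$ determines its value.
\end{proof}

\section{The vertical arrows: reciprocal metrics and stable bundles}\label{sec:KH}

\begin{theorem}\label{thm:KH}
Let $E$ be a bundle of index zero on $T$.
\begin{enumerate}
\item $E$ has a reciprocal metric if and only if it is $\chi$-polystable.
\item Any two reciprocal metrics differ by an automorphism of $E$. If $E$ is $\chi$-stable, they differ by a constant.
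\item If $E$ is $\chi$-stable and $h$ is any continuous metric, the iterates $N^{2j}(h)$ converge in $C^\infty$ to a reciprocal metric.
\end{enumerate}
\end{theorem}

\subsection{From a reciprocal metric to stability}

Let $h$ be reciprocal, so that \eqref{rec} holds, and let $F\subset E$ have rank $n'$ with $0<n'<n$. For almost every $x$ and $\xi$, let $P(x)$ be the orthogonal projection onto $F_x$, and $Q(\xi)$ the one onto $H^0(T,F\otimes L_\xi)\subset\Eh_\xi$. Then $sQ=PsQ$, so
\[\frac{k(F)}k=\iint|sQ|^2=\iint|PsQ|^2\le\iint|Ps|^2=\frac{n'}n.\]
If the inequality is always strict, $E$ is $\chi$-stable. If equality holds for some $F$, then $Ps=sQ$, and $P$ is holomorphic by Lemma \ref{lem:hol}. So $E$ splits orthogonally and holomorphically. Both summands have index zero and Bergman density $k/n$. Induction on the rank shows that $E$ is $\chi$-polystable.

For uniqueness, let $(e^u,e^v)$ represent a second reciprocal metric and its transform. Put
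\[s_t=e^{tu/2}se^{tv/2},\qquad f(t)=\iint|s_t|^2.\]
Both $s_0$ and $s_1$ satisfy \eqref{rec}. Hence
\[f'(0)=f'(1)=\frac1n\int\tr u\,dx+\frac1k\int\tr v\,d\xi.\]
Since $f''(t)=\iint|us_t+s_tv|^2$, it follows that $us+sv=0$. By Lemma \ref{lem:hol}, $u$ is holomorphic, and the two metrics differ by the automorphism $e^{u/2}$. The eigenvalues of $u$ are constant and its eigenbundles split $E$. So $u$ is a scalar when $E$ is $\chi$-stable. This proves (2).

\subsection{From stability to a reciprocal metric}

An orthogonal sum of reciprocal metrics with equal ratios $k/n$ is reciprocal. It therefore remains to prove (3), and we assume that $E$ is $\chi$-stable.

For endomorphisms $A$ of $E$ and $K$ of $\Eh$, set
\[\tau(A)=\frac1n\int\tr A\,dx,\qquad\tau(K)=\frac1k\int\tr K\,d\xi,\qquad\Phi(A,K)=\iint\tr(AsKs^*).\]
The pairing $\Phi$ is monotone in each variable on nonnegative endomorphisms. Let $\epsilon=1/(4nk)$. Stability enters only through the next lemma.

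\begin{lemma}\label{lem:hall}
There is $c>0$ such that $\Phi(P,Q)\ge c$ for all measurable fields of orthogonal projections $P$ on $E$ and $Q$ on $\Eh$ with
\[\tau(P)\ge\epsilon,\qquad\tau(Q)\ge\epsilon,\qquad\tau(P)+\tau(Q)\ge1-\epsilon.\]
\end{lemma}
\begin{proof}
Suppose that $\Phi(P_j,Q_j)\to0$ for such projections. Pass to weak-$*$ limits $A$ and $K$ in $L^\infty$. They satisfy $0\le A\le1$, $0\le K\le1$, and the same three inequalities. The sections $\int sQ_js^*d\xi$ are equicontinuous, so they converge uniformly, and $\Phi(A,K)=0$. Thus $AsK=0$ almost everywhere. By Fubini's theorem there is a set $\Xi\subset T^*$ of full measure such that $A\sigma=0$ almost everywhere on $T$ whenever $\xi\in\Xi$ and $\sigma\in\operatorname{im}K(\xi)$.

Among these sections choose a largest family $\sigma_1,\dots,\sigma_{n'}$ that is linearly independent at the generic point of $T$. Here $\sigma_i\in\Eh_{\xi_i}$, and $n'\ge1$ because $K\ne0$. Let $F$ be the saturation of the image of $\bigoplus_iL_{\xi_i}^{-1}\to E$. The endomorphism $A$ kills $F$ almost everywhere. Since $A\ne0$, we get
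\[n'<n,\qquad\tau(A)\le1-\frac{n'}n.\]
By maximality, each $\sigma\in\operatorname{im}K(\xi)$ with $\xi\in\Xi$ lies generically in $F\otimes L_\xi$. As $E/F$ is torsion free, $\sigma$ is a section of $F\otimes L_\xi$. So $\rk K\le k(F)$ almost everywhere, and stability gives
\[\tau(K)\le\frac{k(F)}k\le\frac{n'}n-\frac1{nk}.\]
Hence $\tau(A)+\tau(K)\le1-4\epsilon$, a contradiction.
\end{proof}

For continuous positive $A$ and $K$, define
\[D(A,K)=\tau(\log A)+\tau(\log K).\]
Both $\Phi$ and $D$ are invariant under $(A,K)\mapsto(tA,K/t)$.

\begin{lemma}\label{lem:coercive}
For every $D_0$ there is $C$ with the following property. If $\Phi(A,K)=1$ and $D(A,K)\ge D_0$, then for some $t>0$ one has $\tau(tA)\le C$, and $tA\ge1$ on a set of measure at least $\frac12$.
\end{lemma}
\begin{proof}
The eigenvalues of $\log A$ form a function on the probability space $T\times\{1,\dots,n\}$. Let $u\colon(0,1)\to\R$ be its nonincreasing rearrangement, and define $v$ from $\log K$ in the same way. Then
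\[D(A,K)=\int_0^1(u+v),\qquad\tau(A)=\int_0^1e^u.\]
The spectral projection $P_a$ of $\log A$ for the interval $[u(a),\infty)$ satisfies $\tau(P_a)\ge a$ and $A\ge e^{u(a)}P_a$. The same holds for $K$. Lemma \ref{lem:hall} then gives
\begin{equation}\label{middle}
u(a)+v(1-\epsilon-a)\le C\qquad(\epsilon\le a\le1-2\epsilon).
\end{equation}

Next let $\theta$ be $\epsilon$ or $2\epsilon$. The projection $P_{1-\theta}$ is the identity outside a set of measure at most $n\theta\le\frac12$. So $A\ge e^{u(1-\theta)}$ on a set of measure at least $\frac12$, and likewise $K\ge e^{v(1-\theta)}$ on such a set. Lemma \ref{lem:thick} and $\Phi(A,K)=1$ give
\begin{equation}\label{L1}
\tau(A)\le Ce^{-v(1-\theta)},\qquad\tau(K)\le Ce^{-u(1-\theta)}.
\end{equation}
Take $\theta=\epsilon$. By Jensen's inequality and monotonicity,
\[\int_0^\epsilon u\le C-\epsilon\,v(1-\epsilon),\qquad\int_{1-2\epsilon}^1u\le\epsilon\,u(1-2\epsilon)+\epsilon\,u(1-\epsilon),\]
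and the same inequalities hold with $u$ and $v$ exchanged. Add these four inequalities to the integral of \eqref{middle}. The terms evaluated at $1-\epsilon$ cancel, leaving
\[D_0\le C+\epsilon\bigl(u(1-2\epsilon)+v(1-2\epsilon)\bigr).\]
Rescale so that $u(1-2\epsilon)=0$. Then $A\ge1$ on a set of measure at least $\frac12$, and $v(1-2\epsilon)$ is bounded below. Inequality \eqref{L1} with $\theta=2\epsilon$ now bounds $\tau(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KH}(3)]
By \eqref{N}, $\Phi(A,N(A))=1$. Apply $\log\lambda\le\lambda-1$ to the eigenvalues of $N(A)^{-1}K$ to obtain
\begin{equation}\label{monotone}
D(A,K)\le D(A,N(A))+\Phi(A,K)-1,
\end{equation}
with equality only if $K=N(A)$. The symmetric inequality also holds.

Let $A_0$ represent $h$, and put $K_j=N(A_j)$ and $A_{j+1}=N(K_j)$. By \eqref{monotone}, the sequence
\[D(A_0,K_0),\ D(A_1,K_0),\ D(A_1,K_1),\ \dots\]
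is nondecreasing. Choose $t_j$ for $(A_j,K_j)$ by Lemma \ref{lem:coercive}. The endomorphisms
\[(K_j/t_j)^{-1}=k\int s^*(t_jA_j)s\,dx\]
are bounded in every $C^l$, and are uniformly positive by Lemma \ref{lem:thick}. Along a subsequence, $K_j/t_j$ therefore converges smoothly to a positive $K$. Along it also $t_jA_{j+1}\to A:=N(K)$ and $K_{j+1}/t_j\to N(A)$. Monotonicity gives $D(A,K)=D(A,N(A))$. By the equality case of \eqref{monotone}, $K=N(A)$, so $A$ is reciprocal.

Finally, let $[c_j,C_j]$ be the smallest interval with $c_jA\le A_j\le C_jA$. The map $N^2$ preserves order, commutes with scaling and fixes $A$, so these intervals are nested. Along a subsequence $C_j/c_j\to1$. Hence $A_j$ converges uniformly to a positive multiple of $A$. The convergence is smooth by \eqref{N}.
\end{proof}

We can now assemble the square.

\begin{theorem}\label{thm:square}
The arrows of \eqref{square} commute, and are bijections between the isomorphism classes of:
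\begin{itemize}
\item bundles of index zero on $T$, of rank $n$ and charge $k$, with a reciprocal metric;
\item bundles of index zero on $T^*$, of rank $k$ and charge $n$, with a reciprocal metric;
\item $\chi$-polystable bundles on $T$ of rank $n$ and charge $k$;
\item $\chi$-polystable bundles on $T^*$ of rank $k$ and charge $n$.
\end{itemize}
The horizontal arrows preserve $\chi$-stability. Moreover, suppose that some rule assigns to every $\chi$-stable bundle on $T$ and on $T^*$ a metric, defined up to scale, and commutes with the Nahm transform. Then it assigns the reciprocal metrics.
\end{theorem}
\begin{proof}
The bijections follow from Theorem \ref{thm:KH} and Propositions \ref{prop:FM} and \ref{prop:forced}. A $\chi$-polystable bundle is $\chi$-stable exactly when it is indecomposable, and the transform preserves indecomposability. A metric $h$ assigned by a rule as in the statement has $N(N(h))$ proportional to $h$, so Proposition \ref{prop:forced} applies.
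\end{proof}

\section{Large twists: Hermitian--Yang--Mills connections}\label{sec:HYM}

Let $L$ be an ample line bundle, with a metric whose Chern form $\omega$ is translation invariant. Use $\omega$ as the K\"ahler form. Let $E$ now be any bundle of rank $n$ that is slope stable for $\omega$, and let $h_\infty$ be its HYM metric \cite{UY}. We identify metrics on $E_m=E\otimes L^m$ with metrics on $E$.

\begin{theorem}\label{thm:limit}
For large $m$, the bundle $E_m$ has index zero and is $\chi$-stable. Its reciprocal metric $h_m$, normalised by $\int\log\det(h_\infty^{-1}h_m)\,dx=0$, satisfies
\[\|h_m-h_\infty\|_{C^l}=O(1/m)\qquad\text{for every }l.\]
\end{theorem}

We follow the scheme of \cite{D01,W05}: we construct approximate solutions and then correct them. Constants in this section do not depend on $m$ or $\xi$.

\subsection{Approximate solutions}

We use three standard facts. Each holds uniformly for metrics $h$ on $E$ in a $C^\infty$-compact set.

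First, the Bochner--Kodaira formula \cite[\S1.4]{MM} gives, for $(0,p)$-forms $\eta$ with values in $E_m\otimes L_\xi$,
\begin{equation}\label{BK}
\|\db\eta\|^2+\|\db^*\eta\|^2=\|\nabla^{0,1}\eta\|^2+\bigl(2\pi mp+O(1)\bigr)\|\eta\|^2.
\end{equation}
So $E_m$ has index zero for large $m$. Its charge is $k=ndm^g+O(m^{g-1})$, where $d=\chi(L)$.

Second, interior elliptic estimates on balls of radius $m^{-1/2}$ give $|\nabla^l\sigma|^2\le C_lm^{g+l}\int|\sigma|^2dx$ for holomorphic sections $\sigma$. With $h$ and $N(h)$ as reference metrics, and derivatives taken along $T$, this says that
\begin{equation}\label{sbound}
|\nabla^ls|\le C_l\,m^{l/2}.
\end{equation}

Third, the Bergman function of $E_m\otimes L_\xi$ has an asymptotic expansion in every $C^l$. The coefficients are universal polynomials in the curvature and its covariant derivatives, and the remainders are uniform for $C^\infty$-bounded families of metrics and connections \cite[Theorems 1.1 and 1.3]{DLM}. The $L_\xi$ are flat and form a compact family, so integration over $\xi$ gives
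\begin{equation}\label{expansion}
B_h\sim dm^g\Bigl(1+\frac{b_1(h)}m+\frac{b_2(h)}{m^2}+\cdots\Bigr),\qquad b_1(h)=\frac i{2\pi}\Lambda_\omega F_h.
\end{equation}
Write $\beta=nB_h/k$. Then $\tau(\beta)=1$, and reciprocity is the equation $\beta=1$.

\begin{lemma}\label{lem:approx}
There are smooth $h_\infty$-self-adjoint endomorphisms $\phi_1,\phi_2,\dots$ such that, for each $r\ge0$, the metric
\[h^{(r)}=h_\infty\Bigl(1+\sum_{j=1}^rm^{-j}\phi_j\Bigr)\]
has $\beta=1+O(m^{-r-2})$ in every $C^l$.
\end{lemma}
\begin{proof}
For $r=0$ this follows from \eqref{expansion}, the HYM equation and $\tau(\beta)=1$. Suppose that $h^{(r)}$ has $\beta=1+m^{-r-2}\rho+O(m^{-r-3})$. Then $\rho$ is $h_\infty$-self-adjoint and $\tau(\rho)=0$. The derivative of $b_1$ at $h_\infty$ is $\frac1{4\pi}\nabla^*\nabla$. Adding the term $m^{-r-1}\phi$ therefore replaces $\rho$ by $\rho+\frac1{4\pi}\nabla^*\nabla\phi$. Since $E$ is simple, the kernel of $\nabla^*\nabla$ consists of the scalars, and we can choose $\phi$ to make this vanish.
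\end{proof}

\subsection{Exact solutions}

Fix $r>6g+2$, and take $h=h^{(r)}$ and $N(h)$ as reference metrics. Then $k\int s^*s\,dx=1$ and $n\int ss^*d\xi=\beta$. For an endomorphism $u$ of $E$, put
\[\hat u=k\int s^*us\,dx,\qquad\BB u=n\int s\hat us^*\,d\xi,\qquad u^0=u-\tau(u).\]
One has $\|\hat u\|_{C^0}\le\|u\|_{C^0}$ in operator norm. By \eqref{sbound}, also
\begin{equation}\label{smoothing}
\|\BB u\|_{C^l}\le Cm^{g+l/2}\|u\|_{L^2}.
\end{equation}
The operator $\BB$ is compact, self-adjoint and nonnegative on $L^2$, since $\langle\BB u,u\rangle=\frac nk\int|\hat u|^2d\xi$. For self-adjoint $u$, the section $\psi=us-s\hat u$ satisfies $\int s^*\psi\,dx=0$. Hence
\begin{equation}\label{energy}
n\|\psi\|^2=\int\tr(u^2\beta)\,dx-\langle\BB u,u\rangle.
\end{equation}
Let $\mathcal U$ be the Banach space of continuous self-adjoint $u$ with $\tau(u)=0$, and write $\BB_0u=(\BB u)^0$.

\begin{lemma}\label{lem:gap}
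For large $m$, the operator $1-\BB_0$ on $\mathcal U$ has an inverse of norm at most $Cm^{3g+2}$.
\end{lemma}
\begin{proof}
Work first in the $L^2$ closure of $\mathcal U$. Let $u$ be a unit eigenvector of $\BB_0$ with eigenvalue $\lambda\ge\frac12$. By \eqref{smoothing}, $\|u\|_{C^l}\le Cm^{g+l/2}$. Along $T$ we have $\db\psi=(\db u)s$. As $\beta\ge\frac12$ and $E$ is simple,
\[n\|\db\psi\|^2\ge\tfrac12\|\db u\|^2\ge c>0.\]
On the other hand, \eqref{sbound} gives
\[\|\db^*\db\psi\|\le C\bigl(\|u\|_{C^2}+m^{1/2}\|u\|_{C^1}\bigr)\le Cm^{g+1}.\]
Since $\|\db\psi\|^2\le\|\psi\|\,\|\db^*\db\psi\|$, we get $\|\psi\|\ge cm^{-g-1}$. By \eqref{energy} and Lemma \ref{lem:approx},
\[1-\lambda\ge n\|\psi\|^2-\|\beta-1\|_{C^0}\ge cm^{-2g-2}.\]
Thus $(1-\BB_0)^{-1}$ has norm at most $Cm^{2g+2}$ on $L^2$. If $u=f+\BB_0u$ with $f\in\mathcal U$, then $u$ is continuous, and \eqref{smoothing} gives
\[\|u\|_{C^0}\le\|f\|_{C^0}+Cm^g\|u\|_{L^2}\le Cm^{3g+2}\|f\|_{C^0}.\qedhere\]
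\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By \eqref{N}, the metric $A=1+u$ is reciprocal exactly when
\[Z(u):=(1+u)^{-1}-n\int s(1+\hat u)^{-1}s^*\,d\xi\]
vanishes. Direct calculation gives $\tau(AZ(u))=0$ for every positive $A$. So a constant scalar $Z(u)$ must be zero, and it is enough to solve $Z(u)^0=0$.

Expand $Z(u)=1-\beta-(1-\BB)u+R(u)$, where
\[R(u)=u^2(1+u)^{-1}-n\int s\,\hat u^2(1+\hat u)^{-1}s^*\,d\xi.\]
We have $R(0)=0$. On the ball of radius $\frac12$ in $C^0$,
\[\|R(u)-R(u')\|\le C(\|u\|+\|u'\|)\,\|u-u'\|.\]
By Lemmas \ref{lem:approx} and \ref{lem:gap}, the map
\[u\longmapsto(1-\BB_0)^{-1}\bigl(1-\beta+R(u)\bigr)^0\]
has norm $O(m^{3g-r})$ at $u=0$. On a ball of radius $Cm^{3g-r}$ in $\mathcal U$, its Lipschitz constant is $O(m^{6g+2-r})$, which tends to zero. It therefore has a fixed point $u$ with $\|u\|_{C^0}\le Cm^{3g-r}$, and $1+u$ is reciprocal.

The equation $Z(u)=0$ can be written
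\[(1+u)^{-1}=\beta+n\int s\bigl((1+\hat u)^{-1}-1\bigr)s^*\,d\xi.\]
With \eqref{sbound}, this shows that $u$ is smooth and that $\|(1+u)^{-1}-1\|_{C^l}\le Cm^{l/2+3g-r}$. By Theorem \ref{thm:KH}, the simple bundle $E_m$ is $\chi$-stable, and its reciprocal metric is unique up to scale. So the normalised metric $h_m$ does not depend on $r$. Given $l$, take $r\ge l/2+3g+1$ to finish the proof.
\end{proof}

\section{Moduli}\label{sec:moduli}

\subsection{The transform is an isometry}

Let $E$ be $\chi$-stable, with $h$ and $h^\dagger$ reciprocal. For $\kappa\in H^1(T,\End E)$, define
\begin{equation}\label{norm}
\|\kappa\|_E^2=\inf\Bigl\{\iint|\psi|^2\ :\ \db_T\psi=as\ \text{ for some Dolbeault representative }a\text{ of }\kappa\Bigr\}.
\end{equation}
Here $\psi$ ranges over smooth sections of $(E\boxtimes E^\dagger)\otimes\PPP$, and $\db_T$ is the Dolbeault operator along $T$.

Let $\EE\to T\times S$ be a holomorphic family of $\chi$-stable bundles of index zero over a complex manifold $S$. Their transforms form a holomorphic family $\EE^\dagger\to T^*\times S$.

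The reciprocal metrics can be chosen smoothly in $S$. Indeed, at a reciprocal metric $\beta=1$. By \eqref{energy} and Lemma \ref{lem:hol}, a self-adjoint element of the kernel of $1-\BB$ is holomorphic, hence scalar. As $\BB$ is smoothing, $1-\BB_0$ is invertible in every $C^l$. The implicit function theorem now applies to the equation $Z(u)^0=0$.

Restrict the first Chern forms to the slices $\{x\}\times S$ and $\{\xi\}\times S$, and average them:
\[\Omega_\EE=\frac1n\int_Tc_1(\EE,h)\,dx+\frac1k\int_{T^*}c_1(\EE^\dagger,h^\dagger)\,d\xi.\]
Multiplying $h$ by a positive function on $S$ divides $h^\dagger$ by that function. So $\Omega_\EE$ is a well defined closed $(1,1)$-form on $S$.

\begin{theorem}\label{thm:isometry}
One has $\Omega_{\EE^\dagger}=\Omega_\EE$. If $\partial_t$ is a holomorphic tangent vector to $S$ with Kodaira--Spencer class $\kappa$, then
\[\Omega_\EE(\partial_t,\partial_{\bar t})=\frac i{2\pi}\|\kappa\|_E^2,\]
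and this vanishes only for $\kappa=0$. Thus $\Omega$ is a K\"ahler form on the smooth locus of the moduli space of $\chi$-stable bundles, and the Nahm transform is an isometry.
\end{theorem}
\begin{proof}
The first assertion follows from the symmetry of the definition and Proposition \ref{prop:forced}.

The section $s$ is holomorphic on $T\times T^*\times S$. Put $\psi=\nabla_ts$, using the Chern connections. Apply $\partial_t\partial_{\bar t}$ to the identity $\iint|s|^2=1$, and use \eqref{rec}. This gives
\[\iint|\psi|^2=\iint\langle F_{t\bar t}\,s,s\rangle=\frac1n\int\tr F^{\EE}_{t\bar t}\,dx+\frac1k\int\tr F^{\EE^\dagger}_{t\bar t}\,d\xi.\]

It remains to see that $\psi$ attains the infimum \eqref{norm}. Commuting derivatives gives $\db_T\psi=as$, where $a$ is the mixed component of the curvature of $\EE$. Up to sign, $a$ represents $\kappa$. Applying $\nabla_t$ to \eqref{rec} gives
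\[\int\psi s^*\,d\xi=0,\qquad\int s^*\psi\,dx=0.\]
So $\psi$ is orthogonal to $us+sv$ for all endomorphisms $u$ of $E$ and $v$ of $\Eh$. If $\db_T\psi'=(a+\db u)s$, then $\psi'-\psi-us$ is holomorphic along $T$, and therefore has the form $sv$. Hence $\|\psi'\|\ge\|\psi\|$. Finally, $\psi=0$ forces $as=0$, and then $a=0$ by \eqref{rec}.
\end{proof}

\begin{theorem}\label{thm:WP}
In the setting of Theorem \ref{thm:limit}, let $a_\infty$ be the $h_\infty$-harmonic representative of $\kappa\in H^1(T,\End E)$. Then
\[\lim_{m\to\infty}2\pi mn\,\|\kappa\|^2_{E_m}=\int_T|a_\infty|^2\,dx.\]
\end{theorem}
\begin{proof}
Let $a_m$ be the $h_m$-harmonic representative, and put $\eta=a_ms$. This form is $\db_T$-closed. By \eqref{rec}, Theorem \ref{thm:limit} and elliptic estimates for $a_m$,
\[n\|\eta\|^2=\|a_m\|^2\to\|a_\infty\|^2,\qquad\|\nabla^{0,1}\eta\|=\|(\nabla^{0,1}a_m)s\|\le C\|\eta\|.\]
By \eqref{BK}, the Dolbeault Laplacian on $(0,1)$-forms is at least $2\pi m-C$. Its Green operator therefore produces a solution of $\db_T\psi=\eta$ with $\|\psi\|^2\le\|\eta\|^2/(2\pi m-C)$.

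Conversely, let $\db_T\psi=as$ with $a$ representing $\kappa$. Since $a_m$ is harmonic, \eqref{rec} gives
\[\langle\psi,\db_T^*\eta\rangle=\langle as,a_ms\rangle=\tfrac1n\langle a,a_m\rangle=\|\eta\|^2.\]
By \eqref{BK}, $\|\db_T^*\eta\|^2\le(2\pi m+C)\|\eta\|^2$. So $\|\psi\|^2\ge\|\eta\|^2/(2\pi m+C)$.
\end{proof}

\subsection{A bound on the charge}

HYM metrics give the Bogomolov inequality for the second Chern character. Reciprocal metrics give an inequality for the top one.

\begin{theorem}\label{thm:bound}
A $\chi$-polystable bundle $E$ of index zero, rank $n$ and charge $k$ satisfies
\[\frac kn\le\frac1{g!}\int_T\Bigl(\frac{c_1(E)}n\Bigr)^g.\]
Equality holds if and only if the reciprocal metric has constant central curvature.
\end{theorem}
\begin{proof}
Put $b=k/n$. Pull $E$ back to $V$, and give $V$ the Haar measure for which $\Gamma$ has covolume one. Regard $\xi$ as a unitary character of $\Gamma$, so that the sections $\sigma_{\xi,j}$ of Section \ref{sec:Nahm} are quasi-periodic sections over $V$. Define
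\[\Pi(x,y)=\int_{T^*}\sum_j\sigma_{\xi,j}(x)\,\sigma_{\xi,j}(y)^*\,d\xi\qquad(x,y\in V).\]
This kernel is holomorphic in $x$ and invariant under the diagonal action of $\Gamma$. Reciprocity says that $\Pi(y,y)=b$. As $\lambda$ runs over $\Gamma$, the values $\Pi(x+\lambda,y)$ are the Fourier coefficients of the integrand. Parseval's formula therefore gives
\[\int_V|\Pi(x,y)|^2\,dx=\tr\Pi(y,y)=nb.\]

Let $\gamma(z)$ be the Hermitian quadratic form on $V$ for which $\frac i2\partial\db\gamma$ represents $c_1(E)$, and set
\[f(z)=\int_T\log\bigl|\det\bigl(b^{-1}\Pi(y+z,y)\bigr)\bigr|^2\,dy.\]
For each $y$, the Poincar\'e--Lelong formula bounds $\frac i{2\pi}\partial\db$ of the integrand from below by the translate of $-c_1(E,h)$. The average of these translates is $-\frac i2\partial\db\gamma$. So $p=f+\pi\gamma$ is plurisubharmonic, and $p(0)=0$.

The arithmetic--geometric mean inequality and Jensen's inequality give
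\[nb=\int_V\int_T|\Pi(y+z,y)|^2\,dy\,dz\ \ge\ nb^2\int_Ve^{p/n}e^{-\pi\gamma/n}\,dz\ \ge\ nb^2\int_Ve^{-\pi\gamma/n}\,dz.\]
For the last step, note that $\gamma$ is constant on each circle $\{e^{i\theta}z\}$, and that $p$ has nonnegative mean there. Finiteness of the last integral forces $\gamma>0$. The integral then equals $g!/\int_T(c_1(E)/n)^g$, which proves the inequality.

If equality holds, it holds at every step. Thus $p=0$ almost everywhere, and by continuity
\[\Pi(x,y)^*\,\Pi(x,y)=b^2e^{-\pi\gamma(x-y)/n}\qquad\text{for all }x,y.\]
The map $x\mapsto\Pi(x,0)$ is then a holomorphic frame over $V$ in which $h$ is the scalar $b^2e^{-\pi\gamma(x)/n}$. So the curvature is constant and central. Conversely, central curvature gives $\operatorname{ch}(E)=ne^{c_1(E)/n}$, and hence equality.
\end{proof}

Applying the theorem to $E^\dagger$ gives a second inequality, with rank and charge exchanged. For $g=2$ the theorem is the Bogomolov inequality. For $g=1$ equality always holds. In that case reciprocal metrics are exactly those of constant central curvature, and \eqref{square} is the square for elliptic curves found in \cite{GHPT}.

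\appendix
\section{Summary of notation}
\begin{itemize}
\item $T=V/\Gamma$ and $T^*$ are dual abelian varieties of dimension $g$, with points $x$ and $\xi$.
\item $E$ has rank $n$ and charge $k$. Its transform is $\Eh$, the dual of $\Eh$ is $E^\dagger$, and $s$ is the evaluation section.
\item $N$ is the Nahm transform on metrics, $h^\dagger=N(h)$, and $B_h=k\beta/n$ is the Bergman density.
\item $A$ and $K$ represent metrics on $E$ and $E^\dagger$. The normalised integral of the trace is $\tau$.
\item $E_m=E\otimes L^m$ has reciprocal metric $h_m$, and $h_\infty$ is the HYM metric of $E$.
\end{itemize}

\end{document}
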